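\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{definition*}{Definition}

\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\HDh}{\HD_{\rm hyp}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Ca}{\mathcal C}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf 1}

\title[Dimension of transcendental Julia sets]{On Hausdorff dimension of Julia sets of entire functions with non-escaping continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Julia set of a transcendental entire function has hyperbolic dimension, hence Hausdorff dimension, larger than 1 whenever the function has a non-escaping Fatou component, a non-repelling periodic point, or a continuum of points with bounded orbits. Nothing is assumed about growth or singular values. Even for attracting cycles this was known only under additional hypotheses.

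We obtain the same conclusion for functions with a doubly parabolic Baker domain.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f$ is a transcendental entire function and $J(f)$ is its Julia set. A \emph{continuum} is a compact connected subset of $\C$ with more than one point.

Baker \cite{baker} showed that $J(f)$ contains a continuum, so its Hausdorff dimension satisfies $\HD(J(f))\ge1$. Bishop \cite{bishop} showed that equality can occur. In his example all Fatou components are wandering domains escaping to infinity. A problem of Hamilton in Hayman's list \cite{HL} asks whether boundaries of Fatou components of entire functions have dimension larger than 1, circles and lines excepted. The boundary of the full basin of an attracting or parabolic cycle is $J(f)$, so the global form of this problem is the following.

\smallskip
\emph{Can a transcendental entire function with an attracting cycle, or with any other non-escaping Fatou component, have a Julia set of dimension 1?}
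\smallskip

The known partial answers are of two kinds. The first kind restricts the singular values. Stallard \cite{stallard} proved $\HD(J(f))>1$ when they form a bounded set. Bara\'nski, Karpi\'nska and Zdunik \cite{BKZ} treated maps with a logarithmic tract, and Waterman \cite{waterman} treated certain direct tracts. The second kind restricts the basin. Bara\'nski, Karpi\'nska, Mart\'i-Pete, Pardo-Sim\'on and Zdunik \cite{BKMPZ} proved that the boundary of a \emph{bounded} immediate attracting basin has dimension larger than 1. They also covered some unbounded attracting and parabolic basins, again under conditions on singular values. Polynomial-like restrictions fall under \cite[Comment 2]{PZ}.

We answer the question in the negative in full generality. The key statement concerns the shrinking of preimages.

\begin{theorem}\label{thm:key}
Let $d_n(R)$ be the supremum of the diameters of the components of $\D(0,R)\cap f^{-n}(\D(0,R))$. If $\limsup_{n\to\infty}d_n(R)>0$ for some $R$, then $\HDh(J(f))>1$.
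\end{theorem}

Here $\HDh(J(f))$ is the \emph{hyperbolic dimension}. It is the supremum of the Hausdorff dimensions of compact sets $\Lambda$ such that $f(\Lambda)\subset\Lambda$ and $|(f^n)'|>1$ on $\Lambda$ for some $n$. Such sets lie in $J(f)$, so $\HD(J(f))\ge\HDh(J(f))$. The hyperbolic dimension is unchanged by passing to an iterate or to an affine conjugate.

In Section \ref{sec:main} we prove Theorem \ref{thm:key} and deduce our main result.

\begin{theorem}\label{thm:main}
Each of the following conditions implies $\HDh(J(f))>1$.
\begin{enumerate}
\item[(a)] Some point of the Fatou set does not tend to $\infty$ under iteration. For instance, $f$ has an attracting or parabolic basin, a Siegel disc, or an oscillating wandering domain.
\item[(b)] There is a continuum all of whose points have bounded orbits.
\item[(c)] Some periodic point of $f$ is not repelling.
\end{enumerate}
\end{theorem}

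By Bishop's example, escaping Fatou components do not suffice in general. Some of them do, as we show in Section \ref{sec:baker}.

\begin{theorem}\label{thm:baker}
If $f(z)/z\to1$ along a curve tending to $\infty$, then $\HDh(J(f))>1$. In particular this inequality holds if $f$ has a Baker domain of period $p$ containing an orbit $z_n=f^{pn}(z_0)$ with $z_{n+1}/z_n\to1$, for example a doubly parabolic one.
\end{theorem}

For polynomials the model results are those of Zdunik \cite{zdunik} and of Przytycki and Zdunik \cite{PZ}; for recent work on rational maps see \cite{GX}. Our strategy comes from \cite[Section 3]{PZ}, which builds on Inoquio-Renteria and Rivera-Letelier \cite{IR}. There, the inverse branches along an invariant arc contribute a definite amount to the partition sum with exponent 1, at every time. One more branch, away from the arc, makes these contributions combine freely. The pressure at 1 is then positive.

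The lower bound in \cite{PZ} rests on bounded distortion for a polynomial-like map, and we have no such control. We measure the contributions by analytic capacity instead. It can be pulled back by any holomorphic map, however ramified. The extra branch is supplied by the unboundedness of $J(f)$, and freeness takes the form of disjointness of ``layers'' (Proposition \ref{prop:layers}).

\medskip
{\bf Remark.} By \cite{rempe}, $\HDh(J(f))$ equals the dimension of the radial Julia set. So our theorems bound that dimension too, as well as the dimension of the set of points in $J(f)$ with bounded orbits. For general $f$ the latter can be arbitrarily small \cite{berg-bounded}.

\section{Basic notions, charged discs and a criterion}\label{sec:basic}

We use the following standard facts, see \cite{berg}. The set $J(f)$ is unbounded. At most one point, called \emph{exceptional}, has a finite backward orbit. The \emph{blowing-up property} says that if a disc $D$ meets $J(f)$ and a compact set $Y$ does not contain the exceptional point, then $f^n(D)\supset Y$ for all large $n$. In particular
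\begin{equation}\label{eq:blow}
\sup\nolimits_D|f^n|\to\infty .
\end{equation}
Recall also that if a continuum contains $t$ and is not contained in $\D(t,r)$, then it has a subcontinuum in $\overline\D(t,r)$ joining $t$ to $\partial\D(t,r)$. It follows that the boundary of a simply connected domain $W\subsetneq\C$ contains a continuum.

The \emph{analytic capacity} $\gamma(L)$ of a compact set $L$ is the maximum of $|g'(\infty)|=\lim_{z\to\infty}|zg(z)|$ over functions $g$ holomorphic off $L$ with $|g|\le1$ and $g(\infty)=0$. It is monotone, and continuous along decreasing sequences of compact sets. A closed disc of radius $r$ has capacity $r$, and $\gamma(L)\ge\frac14\diam L$ for a continuum. See \cite[Chapter VIII]{gamelin}.

A \emph{density} is a bounded measurable function $\sigma:\C\to\C$ with compact support. Integrals are taken with respect to area, and $\|\sigma\|=\int|\sigma|$. The Cauchy transform
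$$\Ca\sigma(z)=\frac1\pi\int\frac{\sigma(\zeta)}{z-\zeta}\,dA(\zeta)$$
is continuous, vanishes at $\infty$, and satisfies $\db\Ca\sigma=\sigma$ and $(\Ca\sigma)'(\infty)=\frac1\pi\int\sigma$. By mollification, the product rule holds for continuous functions with locally bounded $\db$, and
$$\db(\Ca\sigma\circ F)=(\sigma\circ F)\overline{F'}$$
for non-constant entire $F$. We need one deep result.

\begin{thmA}[Tolsa \cite{tolsa}; see {\cite[Chapters 4 and 6]{tolsabook}}]
There is an absolute constant $c$ such that $\gamma(L\cup L')\le c(\gamma(L)+\gamma(L'))$ for compact sets $L,L'$, and $\gamma(\{|\Ca\sigma|\ge\lambda\})\le c\|\sigma\|/\lambda$ for every density $\sigma$ and every $\lambda>0$.
\end{thmA}

Consequently there is an absolute constant $c_0$ such that, for each continuum $K$ and all densities $\sigma,\tau$,
\begin{equation}\label{eq:weak}
\min_K\,(|\Ca\sigma|+|\Ca\tau|)\le c_0\,\frac{\|\sigma\|+\|\tau\|}{\diam K}.
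\end{equation}

\begin{definition*}
A \emph{net of radius $s$} is a finite family of discs $Q_i=\D(p_i,s)$ with $|p_i-p_j|\ge s/2$ for $i\ne j$. It is a net \emph{on} a compact set $X$ if its centres form a maximal such subset of $X$. In that case it covers the closed $s/2$-neighbourhood of $X$.

A curve \emph{$\eta$-crosses} $Q=\D(p,s)$ if it lies in $\overline Q$ and joins $\D(p,\eta s)$ to $\partial Q$.

A locally bounded measurable function $\rho\ge0$ \emph{$\eta$-charges} $Q$ if there is a density $\nu$ with
$$|\nu|\le\rho\one_Q,\qquad|\Ca\nu|\le1,\qquad\Big|\int\nu\Big|\ge\eta s .$$
\end{definition*}

All our theorems will follow from the next criterion.

\begin{proposition}\label{prop:crit}
For every $B\ge1$ there are $\eta,\varepsilon>0$ with the following property. Let $(Q_i)$ be a net of radius $s$. Suppose that for each $i$ we have an iterate $F_i=f^{n_i}$ with $n_i\ge1$, curves $K_i,E_i$ which $\eta$-cross $Q_i$, and a function $\Phi_i=\Ca\mu_i$, such that
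$$|\Phi_i|\le B,\qquad|\mu_i|\le\frac\varepsilon s\one_{\bigcup_jQ_j},$$
$$|\Phi_i\circ F_i-1|\le\tfrac18\ \text{ on }K_i,\qquad|\Phi_i\circ F_i|\le\tfrac18\ \text{ on }E_i .$$
Then $\HDh(J(f))>1$.
\end{proposition}

The proof needs three lemmas. The first one replaces the distortion estimate of \cite{PZ}. Its proof uses the classical duality for analytic capacity, here with a weight.

\begin{lemma}\label{lem:local}
For every $B\ge1$ there is $\eta=\eta(B)\in(0,1)$ such that the following holds. Let $u:\C\to\C$ be continuous, with $|u|\le B$ and $\db u$ locally bounded. Let curves $K,E$ $\eta$-cross a disc $Q$, with $|u-1|\le\frac14$ on $K$ and $|u|\le\frac14$ on $E$. Then $|\db u|$ $\eta$-charges $Q$.

Moreover, given $Q$ and a finite set $Z$, there is $r>0$, independent of $u,K,E$, such that $|\db u|\one_{\{\dist(\cdot,Z)\ge r\}}$ still $\eta$-charges $Q$.
\end{lemma}

\begin{proof}
By scaling we may assume that $Q$ is the unit disc $\D$. Put $\rho=|\db u|\one_\D$ and $r_0=1/(1000B)$. Fix $\theta\in(0,r_0/2)$ so small that $2c_0B(1+B)\theta/r_0\le1/20$, and put $\eta=\theta/12$. We claim that for every density $\sigma$,
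\begin{equation}\label{eq:dual}
\|\sigma\|+\int|1+\Ca\sigma|\rho\ \ge\ \theta .
\end{equation}

Suppose not. Put $\psi=1+\Ca\sigma$ and $\tau=\one_\D(u\sigma+\psi\,\db u)$. Then $\|\sigma\|\le\theta$, $\|\tau\|\le B\theta$, and $H=\psi u-\Ca\tau$ is holomorphic in $\D$. Since $\int_\D|\Ca\sigma|\le2\|\sigma\|$, and likewise for $\tau$, we have $\int_\D|H|\le8B$. Hence $|H|\le11B$ on $\D(0,\frac12)$. By the Schwarz lemma, $|H-H(0)|\le1/20$ on $\overline\D(0,r_0)$.

Each of $K,E$ contains a curve in $\overline\D(0,r_0)$ of diameter at least $r_0/2$. By \eqref{eq:weak} and the choice of $\theta$, each of these curves has a point where
$$|H-u|=|u\,\Ca\sigma-\Ca\tau|\le1/20 .$$
Thus $|H(0)-1|\le0.35$ and $|H(0)|\le0.35$, a contradiction. This proves \eqref{eq:dual}.

Consider the pairs $(\sigma,\lambda+\Ca\sigma)$, with $\sigma$ a density and $\lambda\in\C$. They form a subspace of $L^1(\C)\oplus L^1(\rho\,dA)$, which we equip with the sum of the norms. By \eqref{eq:dual}, the functional taking such a pair to $\theta\lambda$ is well defined and has norm at most 1. The Hahn--Banach theorem gives measurable functions $a,b$, bounded by 1, with
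$$\int a\sigma+\int(\lambda+\Ca\sigma)\,b\rho=\theta\lambda\quad\text{for all }\sigma,\lambda .$$
Put $\nu=b\rho$. Taking $\sigma=0$ gives $\int\nu=\theta$. Taking $\lambda=0$ and using $\int\nu\,\Ca\sigma=-\int\sigma\,\Ca\nu$ gives $\Ca\nu=a$ almost everywhere. So $g=\Ca\nu$ is bounded by 1, and $\rho$ $\theta$-charges $\D$.

It remains to remove $Z$. For small $r$ take a function $\chi$ with values in $[0,1]$ and Lipschitz constant at most $1/r$, equal to 1 on the $r$-neighbourhood of $Z$ and to 0 outside the $2r$-neighbourhood. Then
$$\Ca((1-\chi)\nu)=(1-\chi)g+\Ca(g\,\db\chi),\qquad\Big|\int\chi\nu\Big|=\Big|\int g\,\db\chi\Big|\le4\pi r\,\#Z .$$
At any point, the nearest of the discs $\D(z,2r)$, $z\in Z$, contributes at most 4 to $|\Ca(g\,\db\chi)|$. The others contribute $O(r)$, with a constant depending only on $Z$. So for small $r$, depending only on $Z$ and $\theta$, the density $(1-\chi)\nu/6$ has Cauchy transform bounded by 1 and integral of modulus at least $\theta/12$.
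\end{proof}

The second lemma is a weighted form of Vitushkin's approximation scheme; compare \cite[Chapter VIII]{gamelin}.

\begin{lemma}\label{lem:glue}
For every $\eta\in(0,1)$ there is $M=M(\eta)$ such that the following holds. Suppose that $\rho$ $\eta$-charges each disc of a net $(Q_i)$ of radius $s$. Let $\mu$ be a density with $|\mu|\le\frac\varepsilon s\one_{\bigcup Q_i}$, where $\varepsilon>0$ is arbitrary. Then there is a density $\nu$ with
$$|\nu|\le M\varepsilon\rho\,\one_{\bigcup Q_i},\qquad|\Ca\nu-\Ca\mu|\le M\varepsilon,\qquad\int\nu=\int\mu .$$
\end{lemma}

\begin{proof}
We may assume $s=1$. Write $\mu=\sum\mu_i$ with $|\mu_i|\le\varepsilon\one_{Q_i}$. Let $\nu_i$ be a density witnessing that $\rho$ charges $Q_i$, and put $g=\Ca\nu_i$. With $w=z-p_i$, for $|w|>1$ we have
$$\Ca\mu_i=\frac{a_1}w+\frac{a_2}{w^2}+\cdots,\qquad g=\frac{b_1}w+\frac{b_2}{w^2}+\cdots .$$
Here $|a_1|,|a_2|\le\varepsilon$, $|b_1|\ge\eta/\pi$ and $|b_2|\le1$. Also $|\Ca\mu_i|\le2\varepsilon$ everywhere. Put
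$$\alpha=a_1/b_1,\qquad\beta=(a_2-\alpha b_2)/b_1^2,\qquad G_i=\alpha g+\beta g^2 .$$
Then $G_i-\Ca\mu_i$ is $O(\varepsilon)$ everywhere and vanishes to third order at $\infty$. Hence
$$|G_i-\Ca\mu_i|\le M'\varepsilon\min(1,|z-p_i|^{-3}),\qquad|\db G_i|=|(\alpha+2\beta g)\nu_i|\le M'\varepsilon\rho\one_{Q_i},$$
where $M'$ depends only on $\eta$. The centres are $\frac12$-separated, so $\sum_i\min(1,|z-p_i|^{-3})$ and $\sum_i\one_{Q_i}$ are bounded by absolute constants. Take $\nu=\sum\db G_i$. Then $\Ca\nu=\sum G_i$ by Liouville's theorem. The integrals of $\nu$ and $\mu$ agree because the coefficients of $1/w$ do.
\end{proof}

The third lemma is the form of Bowen's formula that we need. Its proof uses hyperbolic times, in the sense of Pliss and Alves \cite{alves}.

\begin{lemma}\label{lem:bowen}
Let $Y$ be a compact set containing no critical or exceptional point of $f$. Put
$$Y_n=\{z:f^j(z)\in Y\text{ for }0\le j\le n\},\qquad I_n(Y)=\int_{Y_n}|(f^n)'| .$$
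If $P:=\limsup\frac1n\log I_n(Y)>0$, then $\HDh(J(f))>1$.
\end{lemma}

\begin{proof}
Fix $0<\alpha<P$. Call $z\in Y_n$ \emph{$n$-good} if $|(f^{n-j})'(f^j(z))|\ge e^{\alpha(n-j)}$ for $0\le j\le n$. Let $I_n^*(Y)$ be the integral of $|(f^n)'|$ over the $n$-good points. If $z\in Y_n$ and $j\in[0,n]$ maximises $e^{-\alpha j}|(f^j)'(z)|$, then $z$ is $j$-good and $|(f^n)'(z)|\le e^{\alpha(n-j)}|(f^j)'(z)|$. Therefore
\begin{equation}\label{eq:good}
I_n(Y)\le\sum_{j=0}^ne^{\alpha(n-j)}I_j^*(Y),
\end{equation}
and so $\limsup\frac1n\log I_n^*(Y)\ge P$.

By compactness there is $\delta>0$ with the following property. For each $y\in Y$, the branch of $f^{-1}$ taking $f(y)$ to $y$ is defined on $\D(f(y),3\delta)$, and its derivative there is bounded by $e^{\alpha/2}/|f'(y)|$. Let $z$ be $n$-good and compose these branches one by one along its orbit. We obtain a branch of $f^{-n}$ on $\D(f^n(z),3\delta)$ which takes $f^n(z)$ to $z$ and has derivative bounded by $e^{-\alpha n/2}$.

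Next we bring the end points close to $J(f)$. Let
$$Y'=\{y\in Y:\dist(y,J(f))\le\delta/2\}.$$
By Marty's theorem, the spherical derivatives of the iterates are uniformly bounded on $Y\setminus Y'$. So there is $m$ such that every $n$-good point with $n\ge m$ belongs to $Y'_{n-m}$. Hence $I_n^*(Y)\le(\max_Y|f'|)^mI_{n-m}(Y')$. Applying \eqref{eq:good} to $Y'$, we see that the sequence $I^*_n(Y')$ is unbounded.

Cover $Y'$ by finitely many discs $\D(b,\delta)$ with $b\in J(f)$. For such a disc $D$, write $D'=\D(b,2\delta)$. Let $\mathcal F_n$ be the finite set of branches of $f^{-n}$ on $D'$ obtained from $n$-good points $z$ with $f^n(z)\in D$. These points contribute at most $\sum_{\varphi\in\mathcal F_n}\int_D|\varphi'|$ to $I_n^*(Y')$. By Koebe's theorem we can therefore fix $D$ so that
\begin{equation}\label{eq:sum}
\limsup_{n\to\infty}\sum_{\varphi\in\mathcal F_n}\inf_D|\varphi'|=\infty .
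\end{equation}
For each $n$ the sets $\varphi(D')$, $\varphi\in\mathcal F_n$, are pairwise disjoint and meet $Y$. Their diameters tend to 0 uniformly as $n\to\infty$.

Choose $k$ with $f^k(D)\supset Y$. Then $Y$ is covered by finitely many discs $\Delta_1,\dots,\Delta_q$, each of which is the image under $f^k$ of a subdomain of $D$ by a proper map branched at most over the centre. For large $n$, each $\varphi(D')$ lies in some $\Delta_j$. Discard the at most $q$ branches whose images contain one of the centres; this lowers the sum in \eqref{eq:sum} by at most $q$. Each remaining $\varphi$ can be followed by a branch of $f^{-k}$ with values in $D$. The derivative of that branch has modulus at least $1/\sup_D|(f^k)'|$.

For a suitable $n$ we thus obtain finitely many branches $\phi:D'\to D$ of $f^{-(n+k)}$, with disjoint images, such that $\sum_\phi\inf_D|\phi'|>1$. They form a conformal iterated function system with positive pressure at 1. By Bowen's formula \cite{PU}, its limit set has dimension larger than 1. The union of the forward images of the limit set is a compact invariant expanding set for $f$.
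\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
Put $\eta=\eta(B+1)$ and $\varepsilon=1/(8M(\eta))$. Let $Z_i$ be the finite set of points $z\in\overline{Q_i}$ such that $f^j(z)$ is critical or exceptional for some $0\le j<n_i$. Let $r_i$ be given by Lemma \ref{lem:local} for $Q_i$ and $Z_i$, and put $S_i=\{z\in\overline{Q_i}:\dist(z,Z_i)\ge r_i\}$. Define
$$\rho_0=\frac1s\one_{\bigcup Q_i},\qquad\rho_{k+1}=\max_i\ \one_{S_i}\cdot(\rho_k\circ F_i)\,|F_i'| .$$
We show by induction that $8^{-k}\rho_k$ $\eta$-charges every $Q_i$.

For $k=0$ use $\nu=\one_{Q_i}/s$, which has $|\Ca\nu|\le1$ and integral $\pi s$. Assume the claim for $k$ and fix $i$. Lemma \ref{lem:glue} gives $\nu$ with $|\nu|\le8^{-k-1}\rho_k$ and $|\Ca\nu-\Phi_i|\le\frac18$. The function $u=\Ca\nu\circ F_i$ satisfies the hypotheses of Lemma \ref{lem:local} with the bound $B+1$, and
$$|\db u|\le8^{-k-1}(\rho_k\circ F_i)|F_i'| .$$
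Hence $8^{-k-1}\rho_{k+1}$ $\eta$-charges $Q_i$, as claimed. In particular $\int\rho_k\ge\eta s\,8^k$.

The compact set $Y=\bigcup_i\bigcup_{0\le j<n_i}f^j(S_i)$ contains no critical or exceptional point. Put $n_*=\max n_i$. If $k\ge1$ and $\rho_k(z)\ne0$, then $\rho_k(z)=|(f^N)'(z)|/s$ for some $N\in[k,kn_*]$ with $z\in Y_{N-1}$. So
$$\eta s\,8^k\le\frac{\max_Y|f'|}s\sum_{N=k}^{kn_*}I_{N-1}(Y).$$
Thus $\limsup\frac1n\log I_n(Y)\ge(\log8)/n_*>0$, and Lemma \ref{lem:bowen} applies.
\end{proof}

The functions $\Phi_i$ will be averages of the following building blocks.

\begin{lemma}\label{lem:block}
Let $L\subset\overline\D(t,r)$ be compact with $\gamma(L)>0$. Let $p\in\C$ and $R>0$ satisfy $\max(r,R)\le|t-p|/100$. Then there is a function $\Theta_L$, holomorphic off $L$ and vanishing at $\infty$, with
$$|\Theta_L|\le|t-p|/\gamma(L),\qquad|\Theta_L-1|\le\tfrac18\ \text{ on }\D(p,R).$$
\end{lemma}

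\begin{proof}
Let $g$ be holomorphic off $L$, with $|g|\le1$ and $g(\infty)=0$, and let $w\notin L$. The function $(g(z)-g(w))/(z-w)$ is bounded by $2/\dist(w,L)$ and has derivative $-g(w)$ at $\infty$. Hence $|g(w)|\le2\gamma(L)/\dist(w,L)$.

Let $\Theta$ be an extremal function for $L$, with $\Theta'(\infty)=\gamma(L)$. Apply the above to $g(z)=((z-t)\Theta(z)-\gamma(L))/(2r)$, which is bounded by 1 by the maximum principle. For $w\in\D(p,R)$ we get
$$\Big|\frac{(w-t)\Theta(w)}{\gamma(L)}-1\Big|\le\frac{4r}{\dist(w,L)}\le\frac4{98},\qquad\Big|\frac{p-t}{w-t}-1\Big|\le\frac1{99}.$$
So $\Theta_L=(p-t)\Theta/\gamma(L)$ has the required properties.
\end{proof}

Fix a smooth radial mollifier supported in the unit disc. If $\Theta$ is bounded, holomorphic off a compact set $L$ and vanishes at $\infty$, extend it by 0 on $L$, and let $\Theta^\delta$ be its mollification at scale $\delta$. Then $\Theta^\delta=\Theta$ outside the closed $\delta$-neighbourhood $N_\delta(L)$. Moreover, with an absolute constant $c_1$,
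\begin{equation}\label{eq:moll}
\Theta^\delta=\Ca(\db\Theta^\delta),\qquad|\Theta^\delta|\le\sup|\Theta|,\qquad|\db\Theta^\delta|\le\frac{c_1\sup|\Theta|}\delta\one_{N_\delta(L)} .
\end{equation}

\section{Proof of Theorems \ref{thm:key} and \ref{thm:main}}\label{sec:main}

\begin{definition*}
Given $R\ge1$, a compact set $X\subset J(f)$ is \emph{active} if there is $s_0>0$ such that for each $p\in X$ there are integers $n_k\to\infty$ and curves $K_k$ with
$$\dist(p,K_k)\to0,\qquad\diam K_k\ge s_0,\qquad|f^{n_k}|<R\ \text{ on }K_k .$$
\end{definition*}

Compact subsets and finite unions of active sets are clearly active.

\begin{lemma}\label{lem:active}
Let $X$ be active.
\begin{enumerate}
\item[(i)] For $l\ge0$, the set $f^l(X)$ and every compact subset of $f^{-l}(X)$ are active.
\item[(ii)] Let $s<s_0/2$, $p\in X$, $\eta\in(0,1)$ and $R'>0$. Then there are $n\ge1$ and curves $K,E$ which $\eta$-cross $\D(p,s)$, with $|f^n|<R$ on $K$ and $|f^n|>R'$ on $E$.
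\end{enumerate}
\end{lemma}

\begin{proof}
(i) After shortening the curves $K_k$ and decreasing $s_0$, we may assume that they all lie in one compact set and that $K_k$ starts at a point $w_k\to p$. Their images under $f^l$ have diameters bounded below. Otherwise $f^l$ would be constant on a limit continuum. So $f^l(X)$ is active.

Let $X'\subset f^{-l}(X)$ be compact, $p'\in X'$ and $p=f^l(p')$. Choose $x_k\to p'$ with $f^l(x_k)=w_k$, and lift $K_k$ starting from $x_k$. Either the lift reaches $\partial\D(p',1)$, or the whole curve lifts inside $\D(p',1)$. In the second case the lift has diameter at least $s_0/\max_{N_1(X')}|(f^l)'|$. In both cases $|f^{n_k+l}|<R$ on the lift.

(ii) For large $k$, a part of $K_k$ $\eta$-crosses the disc. By \eqref{eq:blow}, $|f^{n_k}|>R'$ somewhere in $\D(p,\eta s)$. The components of $\{|f^{n_k}|>R'\}$ are unbounded by the maximum principle, and this gives $E$.
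\end{proof}

\begin{lemma}\label{lem:exist}
Under the hypothesis of Theorem \ref{thm:key}, there is $R\ge1$ for which every disc meeting $J(f)$ contains an active continuum.
\end{lemma}

\begin{proof}
There are $n_k\to\infty$ and curves $K_k$ in a fixed disc, with diameters bounded below, on which the $f^{n_k}$ are uniformly bounded. Passing to a subsequence, the $K_k$ converge in the Hausdorff metric to a continuum $K$. If $K\subset J(f)$, then $X=K$ is active for large $R$.

Otherwise $K$ meets a Fatou component $W$, and a subsequence of $f^{n_k}$ converges in $W$ to a finite function $h$. If $h$ is not constant, then $W$ is eventually mapped into a Siegel disc \cite[Section 4]{berg}. In that case we replace $W$ by this disc, and $(f^{n_k})$ by a sequence of iterates converging there to the identity. So we may assume that $h$ is constant or the identity.

By the maximum principle and \eqref{eq:blow}, $W$ is simply connected. Let $X\subset\partial W$ be a continuum, and let $s_1=\min(1,\frac13\diam W)$. For $p\in X$ there are curves in $W\cap\overline\D(p,s_1)$ joining points arbitrarily close to $p$ to $\partial\D(p,s_1)$. On each of them $f^{n_k}\to h$ uniformly. So $X$ is active for $R=1+\sup_{W\cap N_1(X)}|h|$.

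Finally let $D$ be a disc meeting $J(f)$. Choose $x\in X$ which is neither exceptional nor a critical value of an iterate; this excludes only countably many points. Some branch of some $f^{-l}$ takes $x$ into $D$. It takes a small subcontinuum of $X$ containing $x$ to a continuum in $D$, which is active by Lemma \ref{lem:active}(i).
\end{proof}

Fix this $R$. Since $J(f)$ is unbounded, we can fix a point $q$ with $|q|\ge200R$ and an active continuum $X\subset\D(q,1)$. The following is our version of the free system of \cite{PZ}.

\begin{proposition}\label{prop:layers}
There is $\kappa>0$ such that for every $m$ there are $m$ pairwise disjoint active sets $L_1,\dots,L_m\subset\overline\D(q,2)$ with $\gamma(L_j)\ge\kappa$.
\end{proposition}

\begin{proof}
Call an active continuum $T\subset\overline\D(t,|t|/100)$ with $|t|\ge100R$ a \emph{target}. Let $\Theta_T$ be given by Lemma \ref{lem:block} with $p=0$. Suppose we have finitely many targets, with $|\Theta_T|\le B$ for all of them. Put $\eta=\eta(B)$, and choose $R'$ so large that all the targets lie in $\D(0,R'/2)$ and all the $|\Theta_T|$ are at most $\frac14$ outside $\D(0,R')$.

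Let $s<\min(1,s_0/2)$, where $s_0$ is the constant of $X$. For $p\in X$ and $Q=\D(p,s)$, take $n,K,E$ from Lemma \ref{lem:active}(ii). For each of our targets and all small $\delta$, Lemma \ref{lem:local} applies to $\Theta_T^\delta\circ f^n$. Hence
\begin{equation}\label{eq:layer}
Q\text{ is $\eta$-charged by a function supported in }\overline Q\cap f^{-n}(N_\delta(T)).
\end{equation}
We distinguish two cases.

\smallskip
\emph{Case 1: for every $A>1$, some $f^l(X)$ meets both circles $|w|=r$ and $|w|=Ar$ for some $r\ge100R$.}

Given $m$, take $A=2^m$ and points $t_j\in f^l(X)$ with $|t_j|=2^jr$, $1\le j\le m$. Let $T_j$ be a subcontinuum of $f^l(X)$ in $\overline\D(t_j,|t_j|/100)$ joining $t_j$ to the boundary circle. The $T_j$ are disjoint targets with $\gamma(T_j)\ge|t_j|/400$. So we can take $B=400$, whatever $m$ is.

Use one disc $Q$, independent of $m$, and put $L_j=\overline Q\cap f^{-n}(T_j)$. These sets are disjoint and active. By \eqref{eq:layer}, $\gamma(\overline Q\cap f^{-n}(N_\delta(T_j)))\ge\eta s/\pi$. Letting $\delta\to0$ gives $\gamma(L_j)\ge\eta s/\pi$.

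\smallskip
\emph{Case 2: the condition of Case 1 fails for some $A$.}

The sets $f^l(X)$ are connected. So Lemma \ref{lem:exist} and the unboundedness of $J(f)$ give two targets so far apart that no $f^l(X)$ meets both. Fix them; this fixes $B$ and $\eta$.

For small $s$ let $(Q_i)$ be a net of radius $s$ on $X$, and let $n_i$ be the time attached above to $Q_i$. Let $T(i)$ be one of the two targets which is disjoint from $f^{n_i}(X)$. Put
$$L=\bigcup_i\overline{Q_i}\cap f^{-n_i}(T(i)),\qquad L^\delta=\bigcup_i\overline{Q_i}\cap f^{-n_i}\big(N_\delta(T(i))\big).$$
The set $L$ is active and is contained in $N_s(X)\setminus X$. By \eqref{eq:layer}, a function supported in $L^\delta$ $\eta$-charges every $Q_i$.

Let $\Theta$ be an extremal function for $\gamma(X)$ and let $\mu=\db\Theta^{s/2}$. By \eqref{eq:moll}, Lemma \ref{lem:glue} applies with $\varepsilon=2c_1$. It gives a function $\Ca\nu$ which is holomorphic off $L^\delta$, is bounded by $1+2c_1M(\eta)$, and has the same derivative at $\infty$ as $\Theta$. Letting $\delta\to0$, we get
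$$\gamma(L)\ge\frac{\gamma(X)}{1+2c_1M(\eta)}=:\kappa ,$$
which does not depend on $s$. We now construct $L_1,L_2,\dots$ successively in this way. Each time we take $s$ smaller than the distance from $X$ to the sets already constructed, so the sets are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Put $B=\max(1,|q|/\kappa)$, and take $\eta,\varepsilon$ from Proposition \ref{prop:crit}. Choose $m\ge2c_1B/\varepsilon$, and let $L_1,\dots,L_m$ be as in Proposition \ref{prop:layers}. Lemma \ref{lem:block}, with $p=0$, gives functions $\Theta_{L_j}$ bounded by $B$. For $s<1$ so small that the sets $N_s(L_j)$ are disjoint, put
$$\Phi=\frac1m\sum_{j=1}^m\Theta_{L_j}^{s/2}.$$
Then $|\Phi|\le B$, $|\Phi-1|\le\frac18$ on $\D(0,R)$, and $|\Phi|\le\frac18$ outside some disc $\D(0,R')$.

Let $(Q_i)$ be a net of radius $s$ on $\bigcup L_j$. The functions $\db\Theta_{L_j}^{s/2}$ have disjoint supports, so \eqref{eq:moll} gives
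$$|\db\Phi|\le\frac{2c_1B}{ms}\one_{\bigcup Q_i}\le\frac\varepsilon s\one_{\bigcup Q_i}.$$
The set $\bigcup L_j$ is active. So, if $s$ is small enough, Lemma \ref{lem:active}(ii) provides $n_i,K_i,E_i$ for every $i$. Proposition \ref{prop:crit} applies with $\Phi_i=\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:key} it suffices to find a continuum on which a subsequence of the iterates is uniformly bounded.

In case (a), normality shows that a small closed disc about the given point will do.

In case (b), the continuum $X$ is the union of the closed sets $\{z\in X:\sup_n|f^n(z)|\le N\}$, $N\in\mathbb N$. By Baire's theorem one of them has interior points relative to $X$, and so it contains a continuum.

In case (c), attracting and parabolic points are covered by (a). An irrationally indifferent point of period $p$ lies in an $f^p$-invariant continuum, by a theorem of P\'erez-Marco \cite{PM}. So it is covered by (b).
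\end{proof}

\section{Proof of Theorem \ref{thm:baker}}\label{sec:baker}

Here the disjoint layers are replaced by pieces of one continuum, taken at different scales around a point.

Let $f(z)/z\to1$ along a curve $\Gamma$ tending to $\infty$. Put $f_k(z)=f(kz)/k$ and $G_k(z)=f_k(z)-z$. For large $k$, the curve $\Gamma/k$ contains a curve $\Gamma_k$ in the annulus $1\le|z|\le2$ joining its boundary circles. We have $\sup_{\Gamma_k}|G_k|\to0$.

\begin{lemma}\label{lem:limit}
There are a subsequence of indices $k$, a continuum $X$ and $s_1>0$ with the following property. Let $p\in X$, $s<s_1$, $\eta\in(0,1)$ and $R'>0$. Then for all large $k$ in the subsequence there are curves $K,E$ which $\eta$-cross $\D(p,s)$, with $|G_k|<s$ on $K$ and $|f_k|>R'$ on $E$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\Gamma_k$ converges to a continuum $\Gamma_\infty$, and $\sup_D|G_k|$ has a limit in $[0,\infty]$ for every disc $D$ with rational centre and radius. Let $\Omega$ be the union of those discs for which the limit is finite. We may assume that $G_k$ converges locally uniformly in $\Omega$. Since $f$ is transcendental, $\Omega\ne\C$. If $p\notin\Omega$, the supremum of $|f_k|$ over any neighbourhood of $p$ tends to $\infty$. This gives $E$, as in Lemma \ref{lem:active}(ii).

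If $\Gamma_\infty\cap\Omega=\emptyset$, take $X=\Gamma_\infty$, $s_1=\frac12$ and $K\subset\Gamma_k$. Otherwise let $W$ be a component of $\Omega$ meeting $\Gamma_\infty$. The limit of $G_k$ vanishes on $W\cap\Gamma_\infty$, which has no isolated points, so it vanishes on $W$. By the maximum principle $W$ is simply connected. Take a continuum $X\subset\partial W$, put $s_1=\min(1,\frac13\diam W)$, and let $K$ be a fixed curve in $W$ which $\eta$-crosses the disc.
\end{proof}

Take $\eta,\varepsilon$ from Proposition \ref{prop:crit} with $B=400$. Fix $m\ge2c_1B/\varepsilon$, and put $d=\frac12\diam X$ and $R=2^{-m}d/100$. Let $(Q_i)$ be a net on $X$ of radius $s<\min(s_1,R/2)$.

Consider one centre $p=p_i$. For $1\le j\le m$ choose $t_j\in X$ with $|t_j-p|=2^{-j}d$. Choose a continuum $T_j\subset X\cap\overline\D(t_j,2^{-j}d/100)$ joining $t_j$ to the boundary circle. The $T_j$ are at mutual distances at least $R$. Lemma \ref{lem:block} gives functions $\Theta_{T_j}$, bounded by 400 and within $\frac18$ of 1 on $\D(p,R)$. Put
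$$\Phi_i=\frac1m\sum_{j=1}^m\Theta_{T_j}^{s/2}.$$
As before, $|\Phi_i|\le B$, $|\db\Phi_i|\le\frac\varepsilon s\one_{\bigcup_l Q_l}$, and $|\Phi_i-1|\le\frac18$ on $\D(p_i,R)$.

Choose $R'$ so that $|\Phi_i|\le\frac18$ outside $\D(0,R')$ for all $i$. For one large $k$, Lemma \ref{lem:limit} gives curves $K_i,E_i$ for all $i$ simultaneously. Moreover $f_k(K_i)\subset\D(p_i,2s)\subset\D(p_i,R)$. Proposition \ref{prop:crit} applies to the function $f_k$, with all $n_i=1$. Since $f_k$ is affinely conjugate to $f$, the first assertion of the theorem follows.

Now let $U$ be a Baker domain of period $p$. It is simply connected \cite{berg}. Put $g=f^p$, and let $z_n=g^n(z_0)$ be an orbit in $U$. The hyperbolic distances $e_n=\varrho_U(z_n,z_{n+1})$ do not increase, so Koebe's theorem gives
$$|z_{n+1}-z_n|\asymp e_n\dist(z_{n+1},\partial U).$$
The domain is doubly parabolic when $e_n\to0$, and in that case $z_{n+1}/z_n\to1$.

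Suppose that $z_{n+1}/z_n\to1$, and let $z$ lie on the geodesic from $z_n$ to $z_{n+1}$. Both $z$ and $g(z)$ are within hyperbolic distance $e_n$ of $z_{n+1}$. Hence both are within Euclidean distance $O(|z_{n+1}-z_n|)=o(|z_n|)$ of it. So the union of these geodesics is a curve tending to $\infty$ along which $g(z)/z\to1$. The first assertion, applied to $g$, completes the proof. \qed

\section{Examples}

Let $g$ be an arbitrary transcendental entire function and let $|\lambda|\le1$. By Theorem \ref{thm:main}(c), the function
$$f(z)=\lambda z+z^2g(z)$$
has $\HDh(J(f))>1$. This includes the case where 0 is a Cremer point, so that no Fatou component is attached to it.

By Theorem \ref{thm:main}(b), the same holds for every real transcendental entire function mapping a non-degenerate compact interval into itself. By Theorem \ref{thm:baker}, it holds for $z+g(z)$ whenever $g$ is bounded on a curve tending to $\infty$.

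\section{Final remarks and questions}

\noindent COMMENT 1. For entire functions, Theorem \ref{thm:key} contains the inequalities $\HD(J(f))>1$ of \cite{stallard,BKZ,waterman}. In each of those settings $f$ is bounded on an unbounded curve $\Gamma$, which we may start at a non-exceptional point $w$. Fix $p\in J(f)$. For all large $n$ there is $x\in\D(p,1)$ with $f^n(x)=w$. The lift of $\Gamma$ starting at $x$ must reach $\partial\D(p,2)$, because $f^n$ is bounded in that disc. This gives curves of diameter at least 1 in $\overline\D(p,2)$ on which the functions $f^{n+1}$ are uniformly bounded.

\medskip
\noindent COMMENT 2. Theorem \ref{thm:key} fails for $z^2$. What is missing there is a target, that is, a piece of the Julia set far outside $\D(0,R)$. This parallels the role of the additional branch in \cite{PZ}. Note also that no uniform gap above 1 is possible. For $\lambda e^z$, which has an attracting fixed point when $\lambda$ is small, the hyperbolic dimension tends to 1 as $\lambda\to0$ \cite{karpinska}.

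\medskip
\noindent COMMENT 3. Our expanding sets lie in $J(f)$, but need not lie in the boundary of a prescribed Fatou component. So we answer Hamilton's problem for full attracting and parabolic basins, in particular for completely invariant components of these types. We make no claim about the boundaries of other individual components.

\medskip
\noindent COMMENT 4. By Theorem \ref{thm:main}, if $\HD(J(f))=1$ then all periodic points are repelling and the whole Fatou set escapes to infinity. Theorem \ref{thm:baker} excludes, in addition, some Baker domains. Our method does not decide the case of the others.

\smallskip
{\bf Question.} How slowly can the points of the Fatou set escape if $\HDh(J(f))\le1$?

\end{document}
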